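\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jb}[1]{\langle#1\rangle}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title[Partial regularity for SQG without the local energy inequality]{Partial regularity for the supercritical surface quasigeostrophic equation without the local energy inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate the spacetime singular set of weak solutions of the surface quasigeostrophic equation with dissipation $(-\Delta)^\alpha$, $\alpha<\frac12$, without assuming any energy inequality, local or global. For $\alpha>\frac5{12}$, the singular set of every bounded solution in the energy class has box-counting dimension at most $5-6\alpha$ and is negligible for the Hausdorff gauge $r^{5-6\alpha}\log(1/r)$. A nontrivial bound persists down to $\alpha\approx0.353$. This improves the bound $\frac1{2\alpha^2}$ of Colombo and Haffter, which concerns the Hausdorff dimension and suitable solutions. The local energy inequality is replaced by a local inequality for the Hamiltonian, which we derive from the equation.
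\end{abstract}

\maketitle

\section{Introduction}

Let $0<\alpha<\frac12$, $T\in(0,\infty]$ and $\Lambda=(-\Delta)^{1/2}$. The dissipative surface quasigeostrophic (SQG) equation for a scalar $\theta:\R^2\times(0,T)\to\R$ reads
\begin{equation}\label{sqg}
\partial_t\theta+u\cdot\nabla\theta+\Lambda^{2\alpha}\theta=0,\qquad u=\nabla^\perp\Lambda^{-1}\theta .
\end{equation}
It is invariant under $\theta\mapsto r^{2\alpha-1}\theta(rx,r^{2\alpha}t)$. The maximum principle is thus a critical bound for $\alpha=\frac12$, where solutions are smooth \cite{KNV,CV}, and a supercritical one in our range. Here smoothness is known to follow from spatial H\"older continuity with exponent above $1-2\alpha$ \cite{CW08}. Partial regularity was first obtained by Colombo and Haffter \cite{CH21}. In \cite{CH22} they showed that, for $\alpha>1/\sqrt6$, the spacetime singular set has Hausdorff dimension at most $\frac1{2\alpha^2}$. Like the theorem of Caffarelli, Kohn and Nirenberg \cite{CKN}, both results are restricted to \emph{suitable} solutions. These are bounded for positive times, and they are assumed to satisfy a local energy inequality for $|\theta-c|^q$, for every constant $c$ and every $q\ge2$.

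In this paper we lower the dimension and remove the suitability. By a \emph{weak solution} we mean any distributional solution of \eqref{sqg} in the energy class $L^\infty(0,T;L^2)\cap L^2(0,T;\dot H^\alpha)$. Its singular set $\Sing\theta$ is the complement of the largest open subset of spacetime on which all spatial derivatives of $\theta$ are locally bounded. Set $\alpha_0:=\frac{17-\sqrt{129}}{16}\approx0.353$ and
\[
d(\alpha):=\begin{cases}
5-6\alpha&\text{if }\frac5{12}\le\alpha<\frac12,\\[3pt]
\dfrac1\alpha+\dfrac{2-4\alpha}{5-4\alpha}&\text{if }\alpha_0<\alpha<\frac5{12}.
\end{cases}
\]
The function $d$ is continuous and smaller than $3$.

\begin{theorem}\label{thm:main}
Let $\alpha\in(\alpha_0,\frac12)$ and let $\theta$ be a bounded weak solution of \eqref{sqg}. For every closed interval $J\subset(0,T)$, the set $\Sing\theta\cap(\R^2\times J)$ is compact and its upper box-counting dimension is at most $d(\alpha)$. In particular $\dim_{\mathcal H}\Sing\theta\le d(\alpha)$. If $\alpha>\frac5{12}$, then moreover
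\[
\mathcal H^{\zeta}(\Sing\theta)=0\qquad\text{for the gauge }\zeta(r)=r^{5-6\alpha}\log(1/r).
\]
\end{theorem}

After a translation in time, the theorem applies to every Leray--Hopf solution that is bounded for positive times, whether suitable or not. This includes all solutions considered in \cite{CH22}; see \cite[Theorem 2.1]{CW09} and \cite[Section 3.3]{CH22}. On the whole interval $(\alpha_0,\frac12)$ one has
\[
d(\alpha)<\frac{4-4\alpha}{2\alpha}<\frac1{2\alpha^2},
\]
and the middle term is the bound that was conjectured to be optimal in \cite{CH21}. The theorem also extends the range of almost everywhere smoothness, and it improves the box-counting estimate of \cite{CH21}, which answers a question raised in \cite{CH22}.

For almost everywhere smoothness, much less than boundedness is needed. Let $\mathcal N(A,r)$ be the least number of balls of radius $r$ covering $A$, and let $\Sing_t\theta:=\{x:(x,t)\in\Sing\theta\}$.

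\begin{theorem}\label{thm:slices}
Let $\alpha\in(\frac5{12},\frac12)$ and let $\theta$ be a weak solution of \eqref{sqg} such that $\theta\in L^p(0,T;L^q)$ for some $p,q\in[1,\infty]$ with $\frac1p+\frac1{\alpha q}<1$. Then for almost every $t$
\[
\sum_{k\ge0}2^{-(4-6\alpha)k}\,\mathcal N(\Sing_t\theta,2^{-k})<\infty .
\]
In particular, the relatively closed set $\Sing\theta$ has zero Lebesgue measure.
\end{theorem}

For instance, $\theta\in L^\infty_tL^{12/5}_x$ suffices. The energy class itself provides exponents with $\frac1p+\frac1{\alpha q}=\frac1{2\alpha}$, so the additional assumption becomes arbitrarily mild as $\alpha\to\frac12$.

\medskip

The usual commutator argument for the balance of $\theta^2$ requires one third of a derivative in $L^3$. A bounded weak solution is only known to have $\frac{2\alpha}3$ derivatives there, and this is why suitability has to be postulated. However, SQG has a second quadratic invariant, the Hamiltonian $\norm{\theta}_{\dot H^{-1/2}}^2$, whose conservation requires only $\theta\in L^3$, as shown by Isett and Vicol \cite{IV}. We localize it in space and in frequency and iterate the resulting inequality. The $\dot H^\alpha$ norm of $\theta$ enters only as a globally integrable quantity which is small in most places. We never propagate it, nor the $L^2$ norm, by means of the equation.

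Several ingredients come from earlier work. The commutator structure of the nonlinearity in negative Sobolev spaces is due to Resnick \cite{Res} and Marchand \cite{Mar}. Frames moving with the averaged velocity are used in \cite{CV,CW09,CH21,CH22}. Rescaling along mollified trajectories and taking maximal functions along them follow Vasseur \cite{Vas} and Yang \cite{Yang}. Energies localized in space and frequency were used by Katz and Pavlovi\'c \cite{KP} and O\.za\'nski \cite{Oz} for the hyperdissipative Navier--Stokes equations. Those two works also dispense with the local energy inequality, but they describe singularities at the end of an interval of regularity, and a weak solution of \eqref{sqg} is not known to have such intervals. Logarithmic refinements of \cite{CKN} go back to Choe and Lewis \cite{CL}.

We do not reach the bound $5-6\alpha$ for $\frac13<\alpha<\frac5{12}$, and we do not treat Leray--Hopf solutions with no integrability beyond the energy class. We prove no lower bound on the size of the singular set. Section \ref{s:strategy} states the intermediate results, which are then proved one by one.

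\section{Strategy of the proof}\label{s:strategy}

From now on $\alpha\in(\frac14,\frac12)$, and all solutions belong to $L^p_tL^q_x$ for fixed exponents with
\[
\chi:=2\alpha-\frac{2\alpha}p-\frac2q>0 .
\]
Bounded solutions correspond to $\chi=2\alpha$. We also fix a number $\gamma$ with
\begin{equation}\label{gamma}
\gamma\ge0\qquad\text{and}\qquad\gamma>\gamma_0:=\frac{2(1-\alpha)(5-12\alpha)}{\chi\,(5-4\alpha)} .
\end{equation}
If $\alpha>\frac5{12}$, the choice $\gamma=0$ is allowed.

\subsection{The $\eps$-regularity theorem}
Take a real radial $\phi\in C_c^\infty(\{\frac12<|\xi|<2\})$ with $\sum_{j\in\Z}\phi(2^{-j}\xi)^2=1$ for $\xi\neq0$, and put
\[
Q_j:=\Lambda^{-1/2}\phi(2^{-j}D),\qquad g_j:=Q_j\theta,\qquad\psi_j:=Q_jg_j,\qquad\theta_j:=\Lambda\psi_j,\qquad u_j:=\nabla^\perp\psi_j .
\]
Then $\theta=\sum_j\theta_j$ and $u=\sum_ju_j$, while $g_j^2$ is the density of the Hamiltonian at frequency $2^j$. We write $\theta_{<n}=\sum_{j<n}\theta_j$ and $u_{<n}=\sum_{j<n}u_j$. The dissipation near the frequency $2^k$ is measured by
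\[
\mathcal G_k(x,t):=\sum_{j\in\Z}2^{-2\kappa|j-k|}\,2^{(1+2\alpha)j}\,\big(\Phi_{\min\{j,k\}}*g_j^2\big)(x,t),\qquad\Phi_m(x):=2^{2m}\jb{2^mx}^{-4},
\]
where $\kappa=\kappa(\alpha,\chi,\gamma)>0$ is a small number fixed in \eqref{kappa}. By Plancherel's theorem,
\begin{equation}\label{ek}
e_k:=\int_0^T\!\!\int_{\R^2}\mathcal G_k\,dx\,dt\qquad\text{satisfies}\qquad\sum_{k\in\Z}e_k\le C\norm{\theta}_{L^2_t\dot H^\alpha_x}^2 .
\end{equation}
We extend $\mathcal G_k$ by zero outside the time interval $(0,T)$.

\begin{theorem}\label{thm:eps}
There is $\eps=\eps(\alpha,p,q,\gamma)>0$ with the following property. Let $\theta\in L^p_tL^q_x$ be a weak solution of \eqref{sqg}, let $k\ge0$ and set
\[
r:=2^{-k},\qquad M:=r^{\chi-1}\max\{1,\norm{\theta}_{L^p_tL^q_x}\},\qquad\tau_k:=M^{-\alpha/\chi}r^{2\alpha}.
\]
Let $X$ be an integral curve of $u_{<k}$. Suppose that $[t_0-3r^{2\alpha},t_0+3r^{2\alpha}]\subset(0,T)$ and
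\begin{equation}\label{small}
\sup_{s>0}\frac1{2s}\int_{t_0-s}^{t_0+s}\mathcal G_k(X(t),t)\,dt\le\frac\eps4\,M^{-\gamma}r^{2-6\alpha}.
\end{equation}
Then every point of the tube $\{(x,t):|t-t_0|<\tau_k,\ |x-X(t)|<r\}$ is regular.
\end{theorem}

The criterion involves a single spatial scale, which gives access to the box-counting dimension. The summability in \eqref{ek} produces the logarithm in Theorem \ref{thm:main}.

\subsection{Fundamental quantities}
In a moving frame, \eqref{sqg} takes the form
\begin{equation}\label{sqgb}
\partial_t\theta+(u-b(t))\cdot\nabla\theta+\Lambda^{2\alpha}\theta=0,\qquad u=\nabla^\perp\Lambda^{-1}\theta,
\end{equation}
with a bounded function $b$ of time. Fix a Schwartz function $\eta\ge0$ with $\int\eta=1$ and $\hat\eta$ supported in $B_1$. Given $R>0$, $\rho\in(0,1]$ and $N\ge3$, we use the weights
\begin{equation}\label{weights}
\omega(x):=\big(1+\rho^{-1}\dist(x,B_R)\big)^{-N},\qquad\varphi:=\omega^4*\rho^{-2}\eta(\cdot/\rho).
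\end{equation}
The local Hamiltonian above the frequency $2^n$, $n\ge0$, and its dissipation are
\[
H:=\sum_{l\ge n}\int\varphi\,g_l^2\,dx,\qquad\mathcal D:=\sum_{l\ge n}2^{2\alpha l}\int\varphi\,g_l^2\,dx .
\]
The error terms are expressed through
\begin{align*}
\mathcal S&:=\norm{\omega\nabla\theta_{<n}}_\infty+\norm{\omega\nabla u_{<n}}_\infty,&\mathcal U&:=\norm{\omega\,(u_{<n}-b)}_\infty,\\
\mu_l&:=\sum_{i=n}^{l+5}2^{i/2}\norm{\omega g_i}_\infty,&a_l&:=\sum_{|j-l|\le5}\norm{\omega g_j}_2 .
\end{align*}

\subsection{The local Hamiltonian inequality}
The following estimate is our substitute for suitability.

\begin{prop}\label{prop:ham}
There are $c,C>0$ and $C_0\ge32$, depending only on $\alpha$ and $N$, such that the following holds. If $\theta\in L^p_tL^q_x$ is a weak solution of \eqref{sqgb} and $2^n\rho\ge C_0$, then $H$ is locally absolutely continuous and, for almost every time,
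\begin{equation}\label{ham}
H'+c\,\mathcal D\le C\sum_{l\ge n}\big(\mathcal S+\rho^{-1}\mathcal U+\rho^{-1}\mu_l\big)\,a_l\,\norm{\omega^2g_l}_2 .
\end{equation}
\end{prop}

The gradients of the high modes do not appear on the right. Those modes contribute only through $\rho^{-1}\mu_l$, which describes transport across the boundary of the ball.

\subsection{Iteration of the local Hamiltonian inequality}
The scaling-critical decay of the local Hamiltonian is $2^{-(5-4\alpha)n}$. We obtain the better exponent $\beta:=5-4\alpha+2\kappa$.

\begin{prop}\label{prop:iter}
There are $\eps\in(0,1)$ and $n_0\in\mathbb N$, depending only on $\alpha,p,q,\gamma$, with the following property. Let $\theta$ be a weak solution of \eqref{sqgb} on a time interval containing $[-2,0]$, with $b(t)=u_{<0}(0,t)$. Let $M\ge1$ with $\norm{\theta}_{L^p_tL^q_x}\le M$, and put $G(t):=\mathcal G_0(0,t)^{1/2}$. If
\begin{equation}\label{small0}
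\int_{-\sigma}^0G^2\,dt\le\eps M^{-\gamma}\sigma\qquad\text{for all }\sigma\in[M^{-\alpha/\chi},2],
\end{equation}
then $\norm{g_j(\cdot,0)}_{L^2(B_1)}\le2^{-\beta j/2}$ for all $j\ge n_0$.
\end{prop}

The following heuristic explains the exponent $\frac5{12}$. If $H$ has critical size, the dissipation absorbs the transport term up to the frequency $2^{\ell n}$, where $\ell\approx\frac{5-4\alpha}{3-4\alpha}$. The inflow carried by higher frequencies is controlled by $\int G^2$, and only a time interval of length about $2^{-2\alpha n}$ matters. This inflow is subcritical when $(2-4\alpha)\ell<2\alpha$, that is, when $\alpha>\frac5{12}$. Otherwise we lose a power of $2^n$, but only until the bound in $L^p_tL^q_x$ takes over, and the factor $M^{-\gamma}$ pays for the loss.

\subsection{Deduction of smoothness}
Subcritical decay improves itself. This is a local counterpart of the criterion of \cite{CW08}. We include a proof because our solutions satisfy no energy inequality.

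\begin{prop}\label{prop:boot}
Let $\theta\in L^p_tL^q_x$ be a weak solution of \eqref{sqg}. If for some $\lambda>5-4\alpha$
\begin{equation}\label{boot}
\sup_{j\ge0}\ \sup_{t_1<t<t_2}2^{\lambda j/2}\norm{g_j(\cdot,t)}_{L^2(B_R(x_0))}<\infty,
\end{equation}
then every point of $B_R(x_0)\times(t_1,t_2)$ is regular.
\end{prop}

\section{Preliminary definitions and results}

\subsection{Notation}
We write $\norm{\cdot}_s$ for the norm of $L^s(\R^2)$, $\jb x=(1+|x|^2)^{1/2}$, and $A\lesssim B$ for $A\le CB$. The \emph{spectrum} of a function is the support of its spatial Fourier transform. Dimensions and Hausdorff measures in spacetime refer to the Euclidean metric. The upper box-counting dimension of $A$ is $\limsup_{r\to0}\log\mathcal N(A,r)/\log(1/r)$.

\subsection{Weak solutions and singular set}
Weak solutions of \eqref{sqgb} are defined as for \eqref{sqg}, the nonlinearity being understood as $\Div(u\theta)$ with $u\theta\in L^\infty_tL^1_x$. We always take the representative that is weakly continuous in time with values in $L^2$. By the equation, each $g_j$ is Lipschitz in time with values in $L^2$. The field $u_{<k}$ is continuous, divergence free, and bounded together with all its spatial derivatives. It therefore has a measure preserving flow.

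A point is \emph{regular} if it has a spacetime neighbourhood on which all spatial derivatives of $\theta$ are bounded. Such a point meets the H\"older criterion for regularity in \cite[Section 3.4]{CH22}, so our bounds apply to the singular set considered there.

\subsection{Weighted multiplier estimates}
We call a function $w>0$ \emph{$\rho$-tempered} if $w(x)\le Cw(y)(1+|x-y|/\rho)^L$ for all $x,y$ and some $C,L$. Products and real powers of such functions are $\rho$-tempered. The weight $\omega$ of \eqref{weights} is $\rho$-tempered with $C=1$ and $L=N$. Consequently
\begin{equation}\label{phi}
\omega^4\lesssim\varphi\lesssim\omega^4,\qquad|\nabla\varphi|\lesssim\rho^{-1}\omega^4,\qquad\text{and the spectrum of $\varphi$ lies in }B_{1/\rho}.
\end{equation}

\begin{lemma}\label{lem:mult}
Let $A=a(2^{-j}D)$ with $a\in C_c^\infty(\R^2)$, and let $w,w'$ be $\rho$-tempered with $2^j\rho\ge1$. Then for $1\le s\le\infty$
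\[
\norm{wAf}_s\lesssim\norm{wf}_s,\qquad\norm{wAf}_\infty\lesssim2^{2j/s}\norm{wf}_s,\qquad\norm{ww'[A,F]f}_s\lesssim2^{-j}\norm{w'\nabla F}_\infty\norm{wf}_s .
\]
The constants depend only on $a$ and on the constants of temperedness.
\end{lemma}

\begin{proof}
The operator $A$ has the kernel $2^{2j}K(2^j(x-y))$ with $K$ Schwartz. Moving a weight from $x$ to any point of the segment $[x,y]$ costs a power of $1+2^j|x-y|$, which $K$ absorbs. The estimates then follow from Young's inequality, combined for the last one with $|F(x)-F(y)|\le|x-y|\sup_{[x,y]}|\nabla F|$.
\end{proof}

Under the same assumptions we get the following bounds, which we use without further mention:
\begin{gather*}
\norm{w\psi_j}_s\lesssim2^{-j/2}\norm{wg_j}_s,\qquad\norm{wg_j}_\infty\lesssim2^j\norm{wg_j}_2,\\
\norm{w\nabla^m\theta_j}_s+\norm{w\nabla^mu_j}_s\lesssim2^{(m+\frac12)j}\norm{wg_j}_s .
\end{gather*}

\section{The local Hamiltonian inequality: proof of Proposition \ref{prop:ham}}

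For $l\ge n$ define
\[
Z_l:=Q_l(\varphi g_l),\qquad W_l:=\nabla Z_l-\varphi\nabla\psi_l=[\nabla Q_l,\varphi]g_l .
\]
By \eqref{phi}, both $\varphi\nabla\psi_l$ and $W_l$ have spectrum in $\{2^{l-2}\le|\xi|\le2^{l+2}\}$. Lemma \ref{lem:mult} gives
\begin{equation}\label{ZW}
\norm{\omega^{-2}Z_l}_2+\rho\norm{\omega^{-2}W_l}_2\lesssim2^{-l/2}\norm{\omega^2g_l}_2,\qquad\norm{\omega^{-3}\nabla W_l}_\infty\lesssim\rho^{-1}2^{l/2}\norm{\omega g_l}_\infty .
\end{equation}
Applying $Q_l$ to \eqref{sqgb} and testing with $\varphi g_l$, we find
\begin{equation}\label{balance}
\frac12\frac d{dt}\int\varphi g_l^2+\int\varphi g_l\Lambda^{2\alpha}g_l=\int\theta\,(u-b)\cdot\nabla Z_l=\mathrm I_l+\mathrm{II}_l+\mathrm{III}_l,
\end{equation}
where
\[
\mathrm I_l:=\int\theta\,(u_{<n}-b)\cdot\nabla Z_l,\qquad\mathrm{II}_l:=\sum_{i\ge n}\int\theta_{<n}\,u_i\cdot\nabla Z_l,\qquad\mathrm{III}_l:=\sum_{i,j\ge n}\int\theta_j\,u_i\cdot\nabla Z_l .
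\]

\textit{Step 1: The dissipation.}
Let $A=\Lambda^\alpha\tilde\phi(2^{-l}D)$, where $\tilde\phi\in C_c^\infty(\R^2\setminus\{0\})$ is real, radial and equal to $1$ near the support of $\phi$. Then
\[
\int\varphi g_l\Lambda^{2\alpha}g_l=\int\varphi\,(Ag_l)^2+\int\big([A,\varphi]g_l\big)Ag_l .
\]
By Lemma \ref{lem:mult}, $\norm{\omega^2Ag_l}_2$ is comparable to $2^{\alpha l}\norm{\omega^2g_l}_2$, and the last integral is at most a constant times $(2^l\rho)^{-1}2^{2\alpha l}\norm{\omega^2g_l}_2^2$ in absolute value. If $C_0$ is large, the left-hand side is therefore comparable to $2^{2\alpha l}\int\varphi g_l^2$.

\textit{Step 2: The terms with a low frequency.}
Integration by parts gives
\[
\mathrm I_l=\frac12\int g_l^2\,(u_{<n}-b)\cdot\nabla\varphi-\int\varphi g_l\,[Q_l,u_{<n}]\cdot\nabla\theta .
\]
The first integral is $\lesssim\rho^{-1}\mathcal U\,a_l\norm{\omega^2g_l}_2$. In the second we expand $\theta=\sum_j\theta_j$. As $u_{<n}$ has spectrum in $\{|\xi|\le2^n\}$, the indices $j\ge l+3$ do not contribute. For $l-4\le j\le l+2$, Lemma \ref{lem:mult} yields
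\[
\norm{\omega^2[Q_l,u_{<n}]\cdot\nabla\theta_j}_2\lesssim2^{-3l/2}\norm{\omega\nabla u_{<n}}_\infty\norm{\omega\nabla\theta_j}_2\lesssim\mathcal S a_l .
\]
The remaining part $f=\theta_{<l-4}$ has spectrum in $\{|\xi|\le2^{l-4}\}$, so that
\[
[Q_l,u_{<n}]\cdot\nabla f=\sum_{l-2\le i<n}Q_l(u_i\cdot\nabla f).
\]
This sum is empty unless $l\le n+1$. In that case $f=(\theta_{<n})_{<l-4}$, whence $\norm{\omega\nabla f}_\infty\lesssim\mathcal S$ and $\norm{\omega^2Q_l(u_i\cdot\nabla f)}_2\lesssim\mathcal Sa_l$. Next,
\[
\mathrm{II}_l=-\sum_{i\ge n}\int Z_l\,u_i\cdot\nabla\theta_{<n},
\]
and only the indices with $|i-l|\le2$ contribute. Using \eqref{ZW}, we obtain altogether
\begin{equation}\label{I+II}
|\mathrm I_l|+|\mathrm{II}_l|\lesssim(\mathcal S+\rho^{-1}\mathcal U)\,a_l\norm{\omega^2g_l}_2 .
\end{equation}

\textit{Step 3: Convergence and cancellation.}
Consider the triple series $\sum_{i,j,l\ge n}\int\theta_ju_i\cdot Y_l$, with $Y_l=\varphi\nabla\psi_l$ or $Y_l=W_l$. Order the three indices as $i_1\le i_2\le i_3$. A term vanishes unless $i_3-i_2\le5$, and it is then bounded by a constant times
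\[
2^{i_1/2}\norm{g_{i_1}}_\infty\cdot2^{i_2/2}\norm{g_{i_2}}_2\cdot2^{i_3/2}\norm{g_{i_3}}_2 .
\]
With constants depending on $\theta$, the first factor is $O(2^{2i_1/q})$ in $L^p_t$. The product of the other two is $O(1)$ in $L^\infty_t$ and $O(2^{-2\alpha i_3})$ in $L^1_t$. By H\"older's inequality, the term is $O(2^{-\chi i_3})$ in $L^1_t$. Hence both series converge absolutely in $L^1_t$ and can be rearranged. Since $u_i\cdot\nabla\psi_l=-u_l\cdot\nabla\psi_i$, the first one sums to zero, and
\begin{equation}\label{III}
\sum_{l\ge n}\mathrm{III}_l=\sum_{i,j,l\ge n}\int\theta_j\,u_i\cdot W_l .
\end{equation}
The sums over $l$ of the terms in Steps 1 and 2 also converge absolutely, with bounds uniform in time, because $\theta\in L^\infty_tL^2_x$. We may thus sum \eqref{balance} over $l\ge n$, and $H$ is locally absolutely continuous.

\textit{Step 4: The flux.}
We estimate \eqref{III}. Put $k=\max\{i,j\}$. The terms with $k<l-3$ vanish. If $l-3\le k\le l+5$, we place the lower of the two modes $\theta_j,u_i$ in $L^\infty$. By \eqref{ZW}, for fixed $l$ these terms sum to at most $C\rho^{-1}\mu_l\,a_l\norm{\omega^2g_l}_2$.

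If $k\ge l+6$, only $|i-j|\le2$ contributes. This set of indices is symmetric in $i$ and $j$, so we may symmetrize. Let $A=2^ka(2^{-k}D)$, where $a\in C_c^\infty$ is real, radial and equal to $|\xi|$ for $\frac18\le|\xi|\le2$. Then $A\psi_j=\theta_j$ and $Au_i=\nabla^\perp\theta_i$, and integration by parts gives
\[
\int(\theta_ju_i+\theta_iu_j)\cdot W_l=\int\psi_j\Big([A,W_l]\cdot u_i-\theta_i\,\nabla^\perp\!\cdot W_l\Big).
\]
By Lemma \ref{lem:mult} and \eqref{ZW}, this is at most a constant times
\[
\norm{\omega^2\psi_j}_2\,\norm{\omega^{-3}\nabla W_l}_\infty\,2^{i/2}\norm{\omega g_i}_2\lesssim\rho^{-1}\,2^{l/2}\norm{\omega g_l}_\infty\,a_j\norm{\omega^2g_j}_2 .
\]
Here $n\le l\le j$, so for fixed $j$ these terms sum to at most $C\rho^{-1}\mu_j\,a_j\norm{\omega^2g_j}_2$. Together with Step 1 and \eqref{I+II}, this proves \eqref{ham}. \qed

\section{Iteration of the local Hamiltonian inequality: proof of Proposition \ref{prop:iter}}

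Recall that $\beta=5-4\alpha+2\kappa$, and set
\[
\ell:=\frac{\beta-4\kappa}{3-4\alpha},\qquad\nu:=(2-4\alpha+2\kappa)\ell-2\alpha+5\kappa .
\]
For $\kappa=0$ we have $\nu=\gamma_0\chi\ell$, and $\ell>2$ because $\alpha>\frac14$. By \eqref{gamma} we can therefore fix $\kappa$ such that
\begin{equation}\label{kappa}
0<\kappa<\min\Big\{\alpha-\frac14,\frac\alpha3\Big\},\qquad(\chi-3\kappa)\ell\ge2\chi,\qquad\nu\le\gamma(\chi-3\kappa)\ell .
\end{equation}
In particular $3<\beta<5$ and $\ell\ge2$. Let $n_0$ be the least integer with $2^{n_0}\ge C_0$, where $C_0$ is the constant of Proposition \ref{prop:ham} for $N=3$. In this section, implicit constants depend only on $\alpha,p,q,\gamma$.

\textit{Step 1: Bounds in terms of $G$.}
The definition of $\mathcal G_0$ gives
\begin{equation}\label{Ghigh}
\norm{\jb x^{-2}g_j}_2\le2^{-(\frac12+\alpha-\kappa)j}G\qquad\text{for }j\ge0 .
\end{equation}
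For $j<0$ it gives $\norm{\jb{2^jx}^{-2}g_j}_2\le2^{-(\frac32+\alpha+\kappa)j}G$, and hence $|\nabla\theta_j|+|\nabla u_j|\lesssim2^{(1-\alpha-\kappa)j}\jb x^2G$. We sum over $j<0$, use $b=u_{<0}(0,\cdot)$, and add the modes $0\le j<n_0$ by means of \eqref{Ghigh}. This yields
\begin{equation}\label{Glow}
|\nabla\theta_{<n_0}|+|\nabla u_{<n_0}|+|u_{<n_0}-b|\lesssim\jb x^3G .
\end{equation}

\textit{Step 2: The first scale.}
Apply Proposition \ref{prop:ham} with $n=n_0$, $R=\rho=1$ and $N=3$, so that $\omega$ is comparable to $\jb x^{-3}$. By Step 1,
\[
\mathcal S+\mathcal U\lesssim G,\qquad\mu_l\lesssim2^{(1-\alpha+\kappa)l}G,\qquad a_l\lesssim2^{-(\frac12+\alpha-\kappa)l}G,\qquad H+\mathcal D\lesssim G^2 .
\]
Since $\norm{\omega^2g_l}_2\lesssim H^{1/2}$ and $\frac12-2\alpha+2\kappa<0$, we get $H'\lesssim G^2H^{1/2}$. By \eqref{small0} we have $\int_{-2}^0G^2\le2\eps$, so $H\lesssim\eps$ at some time in $(-2,-1)$. Integrating from that time, we conclude that
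\begin{equation}\label{first}
\sup_{[-1,0]}\sum_{j\ge n_0}\norm{\jb x^{-6}g_j}_2^2+\int_{-1}^0\sum_{j\ge n_0}2^{2\alpha j}\norm{\jb x^{-6}g_j}_2^2\,dt\lesssim\eps .
\end{equation}

\textit{Step 3: Setting up the induction.}
Define
\[
R_n:=1+\frac1n,\qquad\rho_n:=2^{-\kappa n},\qquad\sigma_n:=2^{-(2\alpha-\kappa)n},\qquad I_n:=[-\sigma_n,0].
\]
The proposition follows once we prove, for all $n\ge n_0$,
\begin{equation}\label{Pn}
\sup_{I_n}\sum_{j\ge n}\norm{g_j}_{L^2(B_{R_n})}^2+\int_{I_n}\sum_{j\ge n}2^{2\alpha j}\norm{g_j}_{L^2(B_{R_n})}^2\,dt\le2^{-\beta n}.
\end{equation}
We will find $n_1\ge n_0+5$, independent of $\eps$ and $M$, such that for $n>n_1$ the bound \eqref{Pn} follows from its validity at all smaller indices. The cases $n\le n_1$ then hold by \eqref{first}, if $\eps$ is chosen small enough.

Let $\omega_n$ be the weight \eqref{weights} with $R=R_n$, $\rho=\rho_n$ and $N=\lceil6/\kappa\rceil$. These weights decrease in $n$, and $\omega_n\lesssim\jb x^{-3}$. For $|x|\ge R_{n-1}$ we have $\dist(x,B_{R_n})\ge|x|/(2n^2)$. Therefore
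\begin{equation}\label{tail}
\omega_n\le\mathbf 1_{B_{R_{n-1}}}+C\,2^{-5n}\jb x^{-6}.
\end{equation}
Fix $n>n_1$. From now on $H,\mathcal D,\mathcal S,\mathcal U,\mu_l,a_l$ refer to the index $n$ and the weight $\omega_n$. Proposition \ref{prop:ham} applies if $n_1$ is large. From \eqref{tail}, \eqref{first} and \eqref{Pn} at the index $n-5$, we obtain
\begin{equation}\label{prev}
\sup_{I_{n-1}}\sum_{l\ge n}a_l^2+\int_{I_{n-1}}\sum_{l\ge n}2^{2\alpha l}a_l^2\,dt\lesssim2^{-\beta n}.
\end{equation}
In particular,
\begin{equation}\label{mu}
\mu_l\lesssim2^{3l/2}\,2^{-\beta n/2}\qquad\text{on }I_{n-1}.
\end{equation}
In the next two steps we show that
\begin{equation}\label{goal}
\int_{I_{n-1}}\sum_{l\ge n}\big(\mathcal S+\rho_n^{-1}\mathcal U+\rho_n^{-1}\mu_l\big)a_l^2\,dt\lesssim2^{-(\beta+\kappa)n}.
\end{equation}

\textit{Step 4: The low frequencies.}
Let $n_0\le j<n$. By \eqref{tail}, \eqref{first} and \eqref{Pn} at the index $j$, we have $\norm{\omega_{j+1}g_j}_2\lesssim2^{-\beta j/2}$ on $I_{n-1}$. Since $\omega_n\le\omega_{j+1}$ and $2^j\rho_{j+1}\ge1$, it follows that
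\[
\norm{\omega_nu_j}_\infty\lesssim2^{(3-\beta)j/2},\qquad\norm{\omega_n\nabla\theta_j}_\infty+\norm{\omega_n\nabla u_j}_\infty\lesssim2^{(5-\beta)j/2}=2^{(2\alpha-\kappa)j}.
\]
With \eqref{Glow}, this gives $\mathcal S\lesssim G+2^{(2\alpha-\kappa)n}$ and $\mathcal U\lesssim G+1$ on $I_{n-1}$. By the Cauchy--Schwarz inequality, $\int_{I_{n-1}}(1+G)\,dt\lesssim\sigma_n^{1/2}$. Using both parts of \eqref{prev} and $\kappa<\alpha/3$, we get
\[
\int_{I_{n-1}}(\mathcal S+\rho_n^{-1}\mathcal U)\sum_{l\ge n}a_l^2\,dt\lesssim\big(2^{\kappa n}\sigma_n^{1/2}+2^{-\kappa n}\big)2^{-\beta n}\lesssim2^{-(\beta+\kappa)n}.
\]

\textit{Step 5: The flux.}
Put $\mathcal F_l:=\rho_n^{-1}\int_{I_{n-1}}\mu_la_l^2\,dt$. The definition of $\ell$ says that
\begin{equation}\label{ell}
\tfrac\beta2=\big(\tfrac32-2\alpha\big)\ell+2\kappa .
\end{equation}
For $l\le\ell n$, the bound \eqref{mu} therefore implies $\mu_l\lesssim2^{2\alpha l}2^{-2\kappa n}$. Hence $\sum_{n\le l\le\ell n}\mathcal F_l\lesssim2^{-(\beta+\kappa)n}$ by \eqref{prev}. For $l>\ell n$ we distinguish two cases.

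\textit{Case 1: $M\le2^{(\chi-3\kappa)\ell n}$.}
Since $2^{i/2}\norm{g_i}_\infty\lesssim2^{2i/q}\norm\theta_q$, we have $\norm{\mu_l}_{L^p(I_{n-1})}\lesssim M2^{(2/q+\kappa)l}$. Interpolating between the two parts of \eqref{prev} gives $\norm{a_l^2}_{L^{p'}(I_{n-1})}\lesssim2^{-2\alpha l/p'}2^{-\beta n}$, where $p'$ is the conjugate exponent of $p$. Thus
\[
\sum_{l>\ell n}\mathcal F_l\lesssim2^{\kappa n}M\,2^{-\beta n}\sum_{l>\ell n}2^{-(\chi-\kappa)l}\lesssim2^{(\kappa-2\kappa\ell-\beta)n}\le2^{-(\beta+\kappa)n}.
\]

\textit{Case 2: $M>2^{(\chi-3\kappa)\ell n}$.}
By \eqref{kappa} we have $M>2^{2\chi n}$ and $M^\gamma\ge2^{\nu n}$. The first inequality gives $\sigma_{n-1}\ge2^{-2\alpha n}\ge M^{-\alpha/\chi}$, so \eqref{small0} is available on $I_{n-1}$. We bound $\mu_l$ by \eqref{mu} and $a_l$ by \eqref{Ghigh}, and then use \eqref{ell}:
\begin{align*}
\sum_{l>\ell n}\mathcal F_l&\lesssim2^{\kappa n}\,2^{-\beta n/2}\sum_{l>\ell n}2^{(\frac12-2\alpha+2\kappa)l}\int_{I_{n-1}}G^2\,dt\\
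&\lesssim2^{-\beta n}\,2^{3\kappa n}\,2^{(2-4\alpha+2\kappa)\ell n}M^{-\gamma}\sigma_n=2^{-(\beta+\kappa)n}\,2^{\nu n}M^{-\gamma}\le2^{-(\beta+\kappa)n}.
\end{align*}
This completes the proof of \eqref{goal}.

\textit{Step 6: Conclusion.}
Since $\norm{\omega_n^2g_l}_2\le a_l$, the estimate \eqref{goal} controls the integral over $I_{n-1}$ of the right-hand side of \eqref{ham}. Moreover,
\[
\mathcal D\ge2^{2\alpha n}H,\qquad H(-\sigma_{n-1})\lesssim2^{-\beta n},\qquad(\sigma_{n-1}-\sigma_n)2^{2\alpha n}\gtrsim2^{\kappa n}.
\]
Gr\"onwall's lemma on $I_{n-1}$, followed by an integration of \eqref{ham} over $I_n$, gives
\[
\sup_{I_n}H+\int_{I_n}\mathcal D\,dt\lesssim\big(\exp(-c\,2^{\kappa n})+2^{-\kappa n}\big)2^{-\beta n}.
\]
As $\varphi\gtrsim1$ on $B_{R_n}$, this implies \eqref{Pn} if $n_1$ is large enough. \qed

\section{Deduction of smoothness: proof of Proposition \ref{prop:boot}}

In this section, constants may depend on $\theta$, on the exponents and on the cylinders, but not on the frequency indices. Let $x_0=0$ and $R'<R''<R$. The kernels of our multipliers decay rapidly, and $\norm{g_j}_2\lesssim2^{-j/2}$. Hence \eqref{boot} implies, for $j\ge0$ and every $m\ge0$,
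\begin{equation}\label{locB}
2^{j/2}|\nabla^mg_j|+|\nabla^m\theta_j|+|\nabla^mu_j|\lesssim2^{(m+\frac{3-\lambda}2)j}\qquad\text{on }B_{R''}\times(t_1,t_2).
\end{equation}
Fix $\delta\in(0,\alpha)$ with $\lambda\ge5-4\alpha+2\delta$. We claim that \eqref{boot} holds with $\lambda+\delta$ in place of $\lambda$ on $B_{R'}\times(t_1',t_2)$, for any $t_1'>t_1$. The same $\delta$ is admissible for all larger $\lambda$. Repeating the claim, we thus obtain \eqref{boot} for every $\lambda$ on every smaller cylinder, and the proposition follows from \eqref{locB}.

To prove the claim, apply Proposition \ref{prop:ham} for large $n$ with $b=0$, radius $R'$, $\rho=2^{-\delta n}$ and $N\ge(\lambda+2)/\delta$. Outside $B_{R''}$ we have $\omega\lesssim2^{-(\lambda+2)n}$, and there we use the bounds that follow from $\theta\in L^\infty_tL^2_x$:
\[
|\nabla\theta_{<n}|+|\nabla u_{<n}|\lesssim2^{2n},\qquad|u_{<n}|\lesssim2^n,\qquad2^{i/2}|g_i|\lesssim2^i .
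\]
Inside $B_{R''}$ we use \eqref{boot} and \eqref{locB}, noting that $\lambda>3$. On $(t_1,t_2)$ we obtain
\[
\mathcal S\lesssim2^{(2\alpha-\delta)n},\qquad\mathcal U+\mu_l\lesssim1+2^{-(\lambda+2)n}2^l,\qquad\sum_{l\ge n}a_l^2\lesssim2^{-\lambda n},\qquad\sum_{l\ge n}2^la_l^2\lesssim1 .
\]
Since $\rho^{-1}\le2^{(2\alpha-\delta)n}$, the inequality \eqref{ham} becomes $H'+c\,2^{2\alpha n}H\lesssim2^{(2\alpha-\delta-\lambda)n}$. Therefore
\[
H(t)\lesssim\exp\big(-c\,2^{2\alpha n}(t-t_1)\big)+2^{-(\lambda+\delta)n},
\]
which proves the claim. \qed

\section{The $\eps$-regularity result: proof of Theorem \ref{thm:eps}}

Let $\eps$ be as in Proposition \ref{prop:iter}. Fix $t_1$ with $|t_1-t_0|<\tau_k$, and note that $\tau_k\le r^{2\alpha}$. With $t=t_1+r^{2\alpha}s$, define
\[
\tilde\theta(y,s):=r^{2\alpha-1}\theta(X(t)+ry,t).
\]
This is a weak solution of \eqref{sqgb} on a time interval containing $[-2,0]$, with $b(s)=r^{2\alpha-1}\dot X(t)=\tilde u_{<0}(0,s)$. Changing variables, we find
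\[
\norm{\tilde\theta}_{L^p_sL^q_y}\le M,\qquad\tilde g_j(y,s)=r^{2\alpha-\frac32}g_{j+k}(X(t)+ry,t),\qquad\tilde{\mathcal G}_0(0,s)=r^{6\alpha-2}\mathcal G_k(X(t),t).
\]
If $\sigma\in[M^{-\alpha/\chi},2]$, the interval $[t_1-\sigma r^{2\alpha},t_1]$ is contained in $[t_0-2\sigma r^{2\alpha},t_0+2\sigma r^{2\alpha}]$. Hence \eqref{small} implies \eqref{small0} for $\tilde\theta$, and Proposition \ref{prop:iter} gives
\[
\norm{g_{j+k}(\cdot,t_1)}_{L^2(B_r(X(t_1)))}\le r^{\frac52-2\alpha}\,2^{-\beta j/2}\qquad\text{for }j\ge n_0 .
\]
This bound is uniform in $t_1$. Since $X$ is continuous, each point of the tube lies in an open cylinder contained in the tube. On such a cylinder \eqref{boot} holds with $\lambda=\beta$, and Proposition \ref{prop:boot} concludes the proof. \qed

\section{Covering argument: proof of Theorems \ref{thm:main} and \ref{thm:slices}}

Constants may now depend on $\theta$. Fix a closed interval $J\subset(0,T)$ and put $S:=\Sing\theta\cap(\R^2\times J)$. We only consider $k\ge k_0$, where $k_0\ge1$ is so large that $r=2^{-k}$ satisfies $4r^{2\alpha}<\dist(J,\R\setminus(0,T))$.

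Let $X_k(\cdot\,;x_0,t_0)$ be the integral curve of $u_{<k}$ through $(x_0,t_0)$. Let $E_k$ be the set of points $(x_0,t_0)\in\R^2\times(0,T)$ for which \eqref{small} fails along this curve. We apply the weak $(1,1)$ inequality for the one-dimensional maximal function on each trajectory and integrate over the trajectories. As the flow preserves measure, we obtain
\begin{equation}\label{Ek}
|E_k|\lesssim M^\gamma r^{6\alpha-2}e_k .
\end{equation}
By Theorem \ref{thm:eps},
\begin{equation}\label{incl}
(x,t)\in S,\quad|t_0-t|<\tau_k,\quad|X_k(t;x_0,t_0)-x|<r\qquad\Longrightarrow\qquad(x_0,t_0)\in E_k .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:slices}]
Here $\chi>0$ by assumption, and we take $\gamma=0$. By \eqref{incl} with $t_0=t\in J$, the $r$-neighbourhood of $\Sing_t\theta$ is contained in the slice $E_k(t)$ of $E_k$. Considering a maximal $r$-separated subset of $\Sing_t\theta$, we get $\mathcal N(\Sing_t\theta,r)\lesssim r^{-2}|E_k(t)|$. By \eqref{Ek} and \eqref{ek},
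\[
\int_J\sum_{k\ge k_0}2^{-(4-6\alpha)k}\,2^{2k}|E_k(t)|\,dt\lesssim\sum_ke_k<\infty .
\]
The integrand is thus finite for almost every $t\in J$, and $J$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take $p=q=\infty$. Then $\chi=2\alpha$, $M$ is comparable to $r^{2\alpha-1}$, and $\tau_k$ is comparable to $r^{\frac12+\alpha}$. Increasing $k_0$, we may assume $\tau_k\ge r$.

\textit{Step 1: Counting balls.}
For $z=(x,t)\in S$ set
\[
V_k(z):=1+\sup\{|u_{<k}(x',t')|:|x'-x|\le r,\ |t'-t|\le r\}.
\]
Suppose that $V_k(z)\le V$. If $|x_0-x|<\frac r2$ and $|t_0-t|<\frac r{2V}$, the curve $X_k(\cdot\,;x_0,t_0)$ stays in $B_r(x)$ between the times $t_0$ and $t$. By \eqref{incl}, the set $E_k$ then contains a cylinder of measure $\frac\pi4r^3/V$, which lies in the ball of radius $r$ around $z$. For $2r$-separated points $z$ these cylinders are disjoint. Hence \eqref{Ek} gives
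\begin{equation}\label{count}
\mathcal N\big(\{z\in S:V_k(z)\le V\},2r\big)\lesssim V\,r^{-(5-6\alpha)-\gamma(1-2\alpha)}\,e_k .
\end{equation}

\textit{Step 2: The box-counting dimension.}
Since $\norm{u_{<0}}_\infty\lesssim\norm\theta_2$ and $\norm{u_j}_\infty\lesssim\norm\theta_\infty$, we have $V_k\lesssim k$ on $S$. By \eqref{count}, the closed set $S$ is bounded, and its upper box-counting dimension is at most $5-6\alpha+\gamma(1-2\alpha)$. Now let $\gamma$ decrease to $\max\{0,\gamma_0\}$. Since
\[
\gamma_0=\frac{(1-\alpha)(5-12\alpha)}{\alpha(5-4\alpha)}=\frac1\alpha+\frac2{5-4\alpha}-3,
\]
the limit of our bound is $d(\alpha)$.

\textit{Step 3: Points with bounded velocity.}
From now on let $\alpha>\frac5{12}$ and $\gamma=0$. For $V\in\mathbb N$ put $S^V:=\{z\in S:\sup_{k\ge k_0}V_k(z)\le V\}$. By \eqref{count} and \eqref{ek},
\[
\sum_{k\ge k_0}2^{-(5-6\alpha)k}\,\mathcal N(S^V,2^{1-k})<\infty .
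\]
Since $\sum_k1/k$ diverges, $\liminf_{k\to\infty}k\,2^{-(5-6\alpha)k}\mathcal N(S^V,2^{1-k})=0$. Therefore $\mathcal H^\zeta(S^V)=0$.

\textit{Step 4: Points with unbounded velocity.}
It remains to treat $S^\infty:=S\setminus\bigcup_VS^V$. Fix $\delta>0$ with $3-2\alpha+8\delta<5-6\alpha$. For large $j$, let $A_j$ be the set of points $(x,t)$ with $\dist(t,J)\le2^{1-j}$ and $|u_j(x,t)|>2^{-\delta j}$. Each $u_j$ is bounded and $\sum_j2^{-\delta j}<\infty$. Hence every $z\in S^\infty$ satisfies $\dist(z,A_j)\le2^{1-j}$ for infinitely many $j$.

The boundedness of the Riesz transforms gives $u\theta\in L^\infty_tL^{2/\delta}_x$. By the equation and Lemma \ref{lem:mult}, $u_j$ is then Lipschitz in spacetime with constant $C2^{(1+\delta)j}$. It follows that $|u_j|>2^{-\delta j-1}$ on the ball of radius $c\,2^{-(1+2\delta)j}$ around any point of $A_j$. On the other hand, $\iint|u_j|^2\,dx\,dt\lesssim2^{-2\alpha j}$. Thus
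\[
\mathcal N(A_j,2^{-j})\lesssim2^{(3-2\alpha+8\delta)j}.
\]
We conclude that $\dim_{\mathcal H}S^\infty\le3-2\alpha+8\delta<5-6\alpha$, and so $\mathcal H^\zeta(S^\infty)=0$. With Step 3 this gives $\mathcal H^\zeta(S)=0$. Exhausting $(0,T)$ by countably many intervals $J$ completes the proof.
\end{proof}

\end{document}
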